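\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\com}{\operatorname{Comm}}
\newcommand{\NAP}{\operatorname{NAP}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DP}{\mathcal{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proof}{\begin{trivlist}\item{\bf{Proof.}}}
  {\hfill\rule{2mm}{2mm}\end{trivlist}}

\title{A single identity for vector fields on the line}
\author{Claude}
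\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  The group attached to the commutative operad is the Fa\`a di Bruno
  group, whose Lie algebra consists of vector fields on the line. This
  Lie algebra satisfies the standard identity of degree $5$. We prove
  that, in characteristic zero, all its identities are consequences of
  this one. This solves the long-standing problem of finding a basis
  for the identities of the Witt algebra $W_1$. As applications, we
  obtain presentations of the Lie suboperad of the Novikov operad and
  of the associative algebra generated by generic vector fields on the
  line.
\end{abstract}

\section{Introduction}

Vector fields on the line form one of the oldest examples of an
infinite-dimensional Lie algebra. They appear whenever power series in
one variable are composed. This Lie algebra, usually called $W_1$, is
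far from being free. It has been known for more than forty years that
it satisfies the standard identity of degree $5$,
\begin{equation}\label{standard}
  \sum_{\sigma\in\sym_4}\sgn(\sigma)\,
  [a_{\sigma(1)},[a_{\sigma(2)},[a_{\sigma(3)},[a_{\sigma(4)},y]]]]=0.
\end{equation}
Whether all its identities follow from this one is a well-known
problem, see \cite{KOU,razbook,FKK}. To our knowledge, it was not even
known that finitely many identities are enough.

The same Lie algebra has a special place in the theory of operads.
Chapoton and Livernet \cite{CL} compare two groups built from a basic
set-operad $\PP$: a group $G_\PP$ of formal series, and its subgroup
$\spec H_\PP$ which comes from a family of posets. For the operad
$\com$, both are the Fa\`a di Bruno group of formal diffeomorphisms,
and every group $G_\PP$ maps to this one. For the operad $\NAP$, the
subgroup is the group of characters of the Connes-Kreimer Hopf algebra
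\cite{CK}, and it surjects onto the Fa\`a di Bruno group. The Lie
algebra of the former group is free \cite{foissy,chapoton}. The
identities of $W_1$ are therefore the laws that one gains by passing
from rooted trees to ordinary power series.

This article determines these laws. The main result, Theorem
\ref{main}, states that in characteristic zero every identity of $W_1$
is a consequence of (\ref{standard}).

Both sides of this statement have been studied before. On the side of
vector fields, Kirillov, Kontsevich and Molev \cite{KKM} investigated
the Lie algebra generated by generic fields, and Molev \cite{molev}
computed its multilinear components as representations of the
symmetric groups. Freitas, Koshlukov and Krasilnikov \cite{FKK} found
a basis of the $\mathbb{Z}$-graded identities. On the side of the
identity (\ref{standard}), Razmyslov \cite{raz85,razbook} described
the simple Lie algebras which satisfy it, and showed that they come
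from vector fields in dimension one. What remained was to exclude
further identities that no simple algebra can detect.

The proof starts from Razmyslov's idea that the ring of functions can
be recovered from the bracket, by alternating three adjoint operators.
On this ring we build a calculus of principal symbols, which is valid
in the Lie algebra defined by (\ref{standard}) alone. The main step is
to show that this calculus controls all the Lie polynomials which are
skew-symmetric in two of their variables. It follows that a new
multilinear identity of smallest degree would be symmetric in every
pair of variables, and a symmetric Lie polynomial is zero. No computer
calculation is involved.

The last section returns to operads and rooted trees. We show that the
identities of the Lie algebra of any non-trivial set-operad follow
from (\ref{standard}), and we give a presentation of the suboperad
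generated by the bracket in the Novikov operad. We also find all the
relations between products of generic vector fields.

\section{Operads and vector fields}

This section sets up the Lie algebras and the identities under study.
We work over $\QQ$. In characteristic zero, identities are determined
by their multilinear parts, and these commute with extension of
scalars. The results therefore hold over any field of characteristic
zero.

\subsection{The Lie algebra of an operad}

Let $\PP$ be a set-operad which is augmented in the sense of
\cite{CL}, so that $\PP(0)$ is empty and $\PP(1)$ is a point. The
space
\begin{equation*}
  \lie_\PP=\bigoplus_{n\geq 2}\QQ\PP(n)_{\sym_n}
\end{equation*}
is a Lie algebra for the commutator of the product $x\circ y=\sum_i
x\circ_i y$, see \cite{KM} and \cite[\S 4]{CL}. Its completion is the
Lie algebra of the group $G_\PP$.

For $\PP=\com$ there is one basis element $c_n$ for each $n\geq 2$,
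and $[c_m,c_n]=(m-n)c_{m+n-1}$. On the other hand, any commutative
ring with a derivation is a Lie algebra for the bracket
\begin{equation}\label{bracket}
  [f,g]=fg'-f'g.
\end{equation}
The \textbf{Witt algebra} $W_1$ is $\QQ[t]$ with this bracket, where
$f$ stands for the vector field $f\,d/dt$. The map $c_n\mapsto -t^n$
identifies $\lie_{\com}$ with the subalgebra $t^2\QQ[t]$.

\subsection{Identities}

Fix an infinite countable set $X$ of variables. A \textbf{Lie
  polynomial} is an element of the free Lie algebra on $X$. It is an
\textbf{identity} of a Lie algebra if it vanishes for all values of
the variables in this algebra. It is a \textbf{consequence} of
(\ref{standard}) if it lies in the ideal generated by the values of
the left-hand side of (\ref{standard}) on Lie polynomials.

Let $\DP$ be the polynomial ring on the symbols $x^{(r)}$, for $x\in
X$ and $r\geq 0$, with the derivation $x^{(r)}\mapsto x^{(r+1)}$ and
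the bracket (\ref{bracket}). Sending $x$ to $x^{(0)}$ maps Lie
polynomials to $\DP$.

\begin{proposition}\label{generic}
  Let $d\geq 1$ and let $\mathfrak{h}$ be a Lie subalgebra of $W_1$
  which contains $t^{1+md}$ for all $m\geq 1$. A Lie polynomial is an
  identity of $\mathfrak{h}$ if and only if its image in $\DP$ is
  zero. In particular, $W_1$ and $\lie_{\com}$ have the same
  identities.
\end{proposition}

\begin{proof}
  The value of a Lie polynomial on elements of $W_1$ is obtained by
  substituting their derivatives in its image in $\DP$. As $t^d-1$ is
  a local coordinate at $t=1$, one can prescribe any finite number of
  derivatives at this point of an element of $t^{1+d}\QQ[t^d]$. So an
  element of $\DP$ which vanishes on $\mathfrak{h}$ is zero.
\end{proof}

\subsection{The standard identity}

In any Lie algebra, consider the operators
\begin{equation*}
  S_k(a_1,\dots,a_k)=\sum_{\sigma\in\sym_k}\sgn(\sigma)\,
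  \ad a_{\sigma(1)}\cdots\ad a_{\sigma(k)}.
\end{equation*}
The identity (\ref{standard}) says that $S_4=0$. We write $T$ for
$S_3$. A sum marked ``cyc'' will always run over the three cyclic
permutations of $a,b,c$. Thus
\begin{equation}\label{defT}
  T(a,b,c)=\cyc \ad a\,\ad[b,c]=\cyc\ad[b,c]\,\ad a.
\end{equation}

\begin{proposition}\label{wronskian}
  In $\DP$, one has $S_4=0$, and $T(a,b,c)$ is the multiplication by
  $-2$ times the Wronskian of $a,b,c$.
\end{proposition}

\begin{proof}
  Each monomial of the differential polynomial $S_k(a_1,\dots,a_k)y$
  carries $k$ derivatives in total. By skew-symmetry, the orders of
  derivation of the $a_i$ are distinct, which requires at least
  $\binom{k}{2}$ derivatives. Hence $S_4=0$, and $T(a,b,c)y$ is a
  constant times the product of $y$ by the Wronskian. In $W_1$, one
  finds $T(1,t,t^2)1=-4$, while the Wronskian of $1,t,t^2$ is $2$.
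\end{proof}

From now on, $L$ denotes the quotient of the free Lie algebra on $X$
by the consequences of (\ref{standard}). By Prop. \ref{wronskian},
there is a morphism of Lie algebras
\begin{equation*}
  \phi: L\to\DP,\qquad x\mapsto x^{(0)}.
\end{equation*}
We have to prove that it is injective.

Both $L$ and $\DP$ are graded by the \textbf{multidegree}, which
records the degree in each variable. A linear or bilinear map defined
on $L$ has multidegree $\alpha$ if it raises multidegrees by $\alpha$.
All the spaces constructed below are spanned by homogeneous elements,
hence are multigraded. For such a space $V$ and a finite subset $I$ of
$X$, we denote by $V(I)$ the component of degree $1$ in the variables
of $I$ and of degree $0$ in the others.

\section{Scalars from the standard identity}

We now construct a commutative ring acting on $L$, which plays the
role of the ring of functions. The use of the operators $T$ for this
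purpose is due to Razmyslov \cite{raz85}, and the relation between
(\ref{standard}) and half-derivations appears in the work of Filippov
\cite{filippov}. Full proofs are given, as we need the statements for
$L$ itself.

\subsection{Three formulas}

\begin{lemma}
  In any Lie algebra, one has
  \begin{align}
    T(a,b,z)y-T(a,b,y)z&=-2\,[[a,b],[y,z]],\label{F1}\\
    [a,[y,[b,z]]]-[b,[y,[a,z]]]&=[y,[[a,b],z]]-[[a,b],[y,z]]-T(a,b,z)y,
    \label{F2}
  \end{align}
  and, writing $T$ for $T(a,b,c)$,
  \begin{equation}\label{F3}
    S_4(y,a,b,c)z-S_4(z,a,b,c)y=[Ty,z]+[y,Tz]-2\,T[y,z].
  \end{equation}
\end{lemma}

\begin{proof}
  Let $M$ be the left-hand side of (\ref{F2}). Sorting the six terms
  of $T(a,b,y)$ by the position of $\ad y$ gives
  \begin{equation}\label{aux}
    T(a,b,y)z=[[a,b],[y,z]]+[y,[[a,b],z]]-M.
  \end{equation}
  By the Jacobi identity,
  \begin{equation*}
    M-[y,[[a,b],z]]=[[a,y],[b,z]]+[[a,z],[b,y]],
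  \end{equation*}
  which is symmetric in $y$ and $z$. So $T(a,b,y)z-[[a,b],[y,z]]$ is
  symmetric too, and this is (\ref{F1}). Substituting (\ref{F1}) in
  (\ref{aux}) gives (\ref{F2}).

  Sorting the terms of $S_4$ in the same way, one gets
  \begin{equation*}
    S_4(y,a,b,c)z=[y,Tz]-\cyc[a,[y,[[b,c],z]]]
    +\cyc[[b,c],[y,[a,z]]]-T[y,z].
  \end{equation*}
  Expand the outer bracket in both sums by the Jacobi identity. By
  (\ref{defT}), each sum produces one copy of $[y,Tz]$, and these two
  copies cancel. What remains is
  \begin{equation*}
    S_4(y,a,b,c)z=[y,Tz]-T[y,z]
    +\cyc\big([[[b,c],y],[a,z]]+[[[b,c],z],[a,y]]\big).
  \end{equation*}
  The last sum is symmetric in $y$ and $z$, whence (\ref{F3}).
\end{proof}

\subsection{The ring of scalars}

For $a\in L$ and $e\in\End(L)$, let $\delta_a e=[\ad a,e]$. This is an
action of $L$ on $\End(L)$ by derivations. The operator $e$ is a
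\textbf{half-derivation} if
\begin{equation*}
  2\,e[y,z]=[ey,z]+[y,ez]\qquad\text{for all }y,z\in L.
\end{equation*}
As $(\delta_y e)z=[y,ez]-e[y,z]$, this condition is equivalent to
\begin{equation}\label{H1}
  (\delta_y e)z=(\delta_z e)y\qquad\text{for all }y,z\in L.
\end{equation}
A half-derivation also satisfies
\begin{align}
  2\,(\delta_a e)y&=[a,ey]+[y,ea],\label{H2}\\
  e\,\ad a&=\ad(ea)+\delta_a e.\label{H3}
\end{align}
Both formulas follow at once from the two definitions.

Let $E$ be the unital subalgebra of $\End(L)$ generated by the
operators $T(a,b,c)$ for $a,b,c\in L$. Its elements will be called
\textbf{scalars}. It is stable under the action of $L$, because
\begin{equation}\label{equivariance}
  \delta_v T(a,b,c)=T([v,a],b,c)+T(a,[v,b],c)+T(a,b,[v,c]).
\end{equation}

\begin{proposition}\label{scalars}
  The algebra $E$ is commutative and consists of half-derivations.
\end{proposition}

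\begin{proof}
  Let $E_1$ be the linear span of the operators $T(a,b,c)$. It is
  stable under $L$ by (\ref{equivariance}), and it consists of
  half-derivations by (\ref{F3}). Let $f\in E_1$. The product
  $a*b=(\delta_a f)b$ is commutative by (\ref{H1}). Since $\delta_a f$
  is a half-derivation, one has
  \begin{equation}\label{cyclic}
    2\cyc(\delta_a f)[b,c]=\cyc\big([a*b,c]-[a*c,b]\big)=0.
  \end{equation}
  (This computation is familiar for transposed Poisson algebras
  \cite{BBGW}.) By (\ref{H1}), the sum $\cyc(\delta_{[b,c]}f)a$
  vanishes as well.

  Let $h=\cyc\delta_a\delta_{[b,c]}f$. By the Jacobi identity, $h$ is
  also equal to $\cyc\delta_{[b,c]}\delta_a f$. The two vanishing sums
  and (\ref{H3}) give
  \begin{equation}\label{twoh}
    \cyc(\delta_a f)\,\ad[b,c]=h,\qquad
    \cyc(\delta_{[b,c]}f)\,\ad a=h.
  \end{equation}
  It follows from (\ref{defT}) that
  \begin{equation*}
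    [T(a,b,c),f]=\cyc\big((\delta_a f)\ad[b,c]
    +(\delta_{[b,c]}f)\ad a+\delta_a\delta_{[b,c]}f\big)=3h.
  \end{equation*}
  Let us show that $h=0$. For $y\in L$, formula (\ref{H1}) applied to
  $\delta_a f$ gives
  \begin{equation*}
    hy=\cyc(\delta_y\delta_a f)[b,c]
    =\cyc(\delta_a\delta_y f)[b,c]+\cyc(\delta_{[y,a]}f)[b,c].
  \end{equation*}
  The first sum on the right vanishes, by (\ref{cyclic}) for $\delta_y
  f$. The second one is $\cyc(\delta_{[b,c]}f)[y,a]$ by (\ref{H1}),
  and this is $-hy$ by (\ref{twoh}). So $hy=-hy$, and $E$ is
  commutative.

  For $e,f\in E$, one then has $(\delta_y(ef))z=f(\delta_y
  e)z+e(\delta_y f)z$. Hence property (\ref{H1}) passes to products,
  and holds for all scalars.
\end{proof}

By Prop. \ref{wronskian}, for each scalar $e$ there is an element
$\phi(e)$ of $\DP$ such that $\phi(ev)=\phi(e)\phi(v)$ for all $v\in
L$. It is unique, since $\DP$ is a domain. This defines a morphism of
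rings $\phi:E\to\DP$.

\section{Symbols}

Here the adjoint operators of $L$ are treated as differential
operators of order one, and the scalars as operators of order zero. We
introduce an algebra of symbols for them, and show that it embeds in
$\DP$ in small degrees as soon as $L$ does.

\subsection{The algebra of symbols}

Consider the symmetric algebra $\Sym_E(L)$ of the $E$-module $L$, with
its product denoted by a dot, and its elements
\begin{equation*}
  J(a,b,c)=\cyc a\cdot[b,c].
\end{equation*}
The \textbf{algebra of symbols} $\Sigma=\bigoplus_{k\geq 0}\Sigma_k$
is the quotient of $\Sym_E(L)$ by the ideal generated by these
elements. Thus $\Sigma_0=E$ and $\Sigma_1=L$. As
$\cyc a(bc'-b'c)=0$ in $\DP$, the two maps $\phi$ extend to a morphism
of rings $\phi:\Sigma\to\DP$.

Let $U_k\subset\End(L)$ be the span of the operators $e\,\ad
a_1\cdots\ad a_j$, where $e\in E$, $a_i\in L$ and $0\leq j\leq k$. Let
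$U_{-1}=0$, and let $U$ be the union of the $U_k$. One has
$U_iU_j\subset U_{i+j}$ and $\delta_a U_k\subset U_k$. The associated
graded algebra of $U$ is commutative, by Prop. \ref{scalars}. The map
$\ad:L\to U_1/U_0$ is $E$-linear by (\ref{H3}), and $\cyc\ad
a\,\ad[b,c]$ lies in $U_0$. So there is a surjective morphism of
graded algebras
\begin{equation*}
  \Sigma\to\bigoplus_{k\geq 0}U_k/U_{k-1}.
\end{equation*}
An element $\pi$ of $\Sigma_k$ is \textbf{a symbol} of $u\in U_k$ if
it maps to the class of $u$. In this case, (\ref{bracket}) shows that
there are $p_r\in\DP$ such that, for all $v\in L$,
\begin{equation}\label{leading}
  \phi(uv)=\phi(\pi)\,\phi(v)^{(k)}+\sum_{r<k}p_r\,\phi(v)^{(r)}.
\end{equation}
If $u$ and $\pi$ are homogeneous of the same multidegree, the $p_r$
can be taken of that multidegree too.

\subsection{Two lemmas}

Let $Q$ be the quotient of $\Sym^2_\QQ(L)$ by the linear span of the
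elements $J(a,b,c)$. It maps onto $\Sigma_2$.

\begin{lemma}\label{inQ}
  In $Q$, and therefore in $\Sigma_2$, one has
  \begin{gather}
    a\cdot[b,v]-b\cdot[a,v]=-[a,b]\cdot v,\label{exchange}\\
    \cyc a\cdot[[b,c],v]=\cyc[b,c]\cdot[a,v]=0.\label{vanish}
  \end{gather}
\end{lemma}

\begin{proof}
  Formula (\ref{exchange}) is the relation $J(a,b,v)=0$. Call $s_1$
  and $s_2$ the two sums in (\ref{vanish}). The cyclic sum of
  (\ref{exchange}) for the triple $(a,[b,c],v)$ is $s_1-s_2=0$. The
  cyclic sum of (\ref{exchange}) for the triple $(a,b,[c,v])$ is
  $s_1=-s_2$.
\end{proof}

\begin{lemma}\label{gluing}
  Let $i,j\geq 0$ and let $\mu$ be a linear map from
  $\Sigma_i\otimes_\QQ\Sigma_j$ to a vector space. Assume the
  following, for all $e\in E$, all $a,b,c\in L$ and all $\pi,\pi'$ of
  the appropriate degrees.
  \begin{enumerate}
  \item $\mu(e\pi\otimes\pi')=\mu(\pi\otimes e\pi')$.
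  \item If $i,j\geq 1$, then $\mu(\pi\cdot a\otimes
    b\cdot\pi')=\mu(\pi\cdot b\otimes a\cdot\pi')$.
  \item If $i=j=1$, then $\cyc\mu(ea\otimes[b,c])=0$.
  \end{enumerate}
  Then $\mu$ factors through the product
  $\Sigma_i\otimes_\QQ\Sigma_j\to\Sigma_{i+j}$.
\end{lemma}

\begin{proof}
  If $i$ or $j$ is zero, this is the first condition. Otherwise, by
  the first two conditions, the expression $\mu(a_1\cdots a_i\otimes
  a_{i+1}\cdots a_{i+j})$ is symmetric, and scalars can be moved from
  one argument to another. So it defines a linear map on
  $\Sym^{i+j}_E(L)$. This map has to vanish on the elements
  $eJ(a,b,c)\cdot a_3\cdots a_{i+j}$. If $i\geq 2$ or $j\geq 2$, one
  can place $eJ(a,b,c)$ inside one of the two tensor factors, where it
  is zero. The remaining case is the third condition.
\end{proof}

\subsection{Injectivity for symbols}

\begin{proposition}\label{symbols}
  Let $m\geq 1$. Assume that $\phi$ is injective on $L(I)$ whenever
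  $|I|\leq m$. Then $\phi$ is injective on $\Sigma_k(I)$ for all
  $k\geq 0$, whenever $|I|<m$.
\end{proposition}

\begin{proof}
  For $k=1$, this is part of the hypothesis. For $k=0$, let $e\in
  E(I)$ with $\phi(e)=0$ and let $y$ be a variable outside $I$. Then
  $\phi(ey)=0$, so $ey=0$. Substituting any element of $L$ for $y$
  shows that $e=0$.

  For $k\geq 2$, we use induction on $|I|$. There is nothing to prove
  if $I$ is empty. For $j\geq -1$, let $H_j$ be the span of the linear
  maps
  \begin{equation*}
    L\to\Sigma_k,\qquad v\mapsto\pi\cdot(uv),\qquad
    \pi\in\Sigma_{k-1},\quad u\in U_j.
  \end{equation*}
  For $j\geq 0$, there is a surjection from
  $\Sigma_{k-1}\otimes\Sigma_j$ to $H_j/H_{j-1}$, which sends
  $\pi\otimes\pi'$ to the class of this map for any $u$ with symbol
  $\pi'$. It satisfies the conditions of Lemma \ref{gluing}. The first
  one holds because the product of $\Sigma$ is $E$-bilinear. The
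  second one holds because, for $\pi\in\Sigma_{k-2}$ and $u\in
  U_{j-1}$, formula (\ref{exchange}) gives
  \begin{equation*}
    \pi\cdot a\cdot[b,uv]-\pi\cdot b\cdot[a,uv]=-\pi\cdot[a,b]\cdot(uv),
  \end{equation*}
  and the right-hand side defines an element of $H_{j-1}$. The third
  one is (\ref{vanish}) multiplied by $e$. One thus obtains a
  surjection
  \begin{equation*}
    \Sigma_{k-1+j}\to H_j/H_{j-1}
  \end{equation*}
  which preserves multidegrees.

  Let $f\in\Sigma_k(I)$ with $\phi(f)=0$. Choose $y\in I$ and let
  $I'=I\setminus\{y\}$. A multilinear Lie monomial which contains $y$
  can be written $uy$, with $u\in U$ not involving $y$. So $f=h(y)$
  for some $j$ and some $h\in H_j(I')$. If $j\geq 0$, the class of $h$
  is the image of some $\rho\in\Sigma_{k-1+j}(I')$. By
  (\ref{leading}), the coefficient of $y^{(j)}$ in $\phi(f)$ is
  $\phi(\rho)$. Hence $\phi(\rho)=0$, and $\rho=0$ by induction. This
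  means that $h\in H_{j-1}$. Repeating the argument, one gets $h=0$
  and $f=0$.
\end{proof}

\section{Main theorem}

We now extend the calculus of symbols to skew-symmetric bilinear maps
from $L\times L$ to $L$, and deduce that $\phi$ is injective.

For $u,u'\in U$, define such a map by
\begin{equation*}
  \beta(u,u')(y,z)=u\big([y,u'z]-[z,u'y]\big).
\end{equation*}
For $k\geq 0$, let $B_k$ be the span of the maps $\beta(u,u')$ with
$u\in U_i$, $u'\in U_j$ and $i+j\leq k-1$. In particular $B_0=0$.
Composition on the left with an element of $U_l$ sends $B_k$ to
$B_{k+l}$. One should think of $B_k$ as made of bidifferential
operators of total order at most $k$.

When factors are moved from $u$ to $u'$, there appear error terms of
the form
\begin{equation*}
  \theta_D(y,z)=D(z)y-D(y)z,
\end{equation*}
where $D$ is a linear map from $L$ to $E$. The key point is to bound
their order.

\begin{lemma}\label{raise}
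  Let $D:L\to E$ be linear and let $a\in L$. If $\theta_D\in B_k$,
  then $\theta_{\delta_a\circ D}\in B_{k+1}$.
\end{lemma}

\begin{proof}
  Let $u$ be the operator $z\mapsto D(z)a$, so that
  $u=D(a)+\theta_D(a,-)$. For $v\in U_i$ and $v'\in U_j$, the operator
  \begin{equation*}
    \beta(v,v')(a,-)=v\,(\ad a)\,v'+v\,\ad(v'a)
  \end{equation*}
  lies in $U_{i+j+1}$. It follows that $u\in U_k$. Formula (\ref{H2})
  for the scalar $D(z)$ reads
  \begin{equation*}
    2\,(\delta_a D(z))y=[a,D(z)y]+[y,uz].
  \end{equation*}
  Subtracting the same formula with $y$ and $z$ exchanged, one gets
  \begin{equation*}
    2\,\theta_{\delta_a\circ D}=(\ad a)\circ\theta_D+\beta(1,u).
  \end{equation*}
  Both terms on the right are in $B_{k+1}$.
\end{proof}

For $j\geq 0$, let $N_j$ be the span of the maps $z\mapsto\delta_{uz}e$,
and let $N'_j$ be the span of the maps $z\mapsto T(a,b,uz)$, where
$u\in U_j$, $e\in E$ and $a,b\in L$.

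\begin{proposition}\label{errors}
  If $D\in N_j$, then $\theta_D\in B_j$. If $D\in N'_j$, then
  $\theta_D\in B_{j+2}$.
\end{proposition}

\begin{proof}
  Assume first that $j=0$, so that $u$ is a scalar and commutes with
  $E$. If $D(z)=\delta_{uz}e$, then (\ref{H1}) gives
  \begin{equation*}
    D(z)y=(\delta_y e)uz=u(\delta_y e)z.
  \end{equation*}
  This is symmetric in $y$ and $z$, so $\theta_D=0$. If
  $D(z)=T(a,b,uz)$, then (\ref{F1}) gives
  \begin{equation*}
    D(z)y=u\,T(a,b,y)z-2\,[[a,b],[y,uz]].
  \end{equation*}
  Using (\ref{F1}) once more, one finds
  \begin{equation*}
    \theta_D=\beta(u\,\ad[a,b],1)-2\,\beta(\ad[a,b],u)\in B_2.
  \end{equation*}

  We continue by induction on $j$. The space $N_{j+1}$ is spanned by
  $N_j$ and the maps $D\circ\ad c$ with $D\in N_j$ and $c\in L$, and
  similarly for $N'_{j+1}$. For the two kinds of generators $D$, the
  map $\delta_c\circ D-D\circ\ad c$ sends $z$ respectively to
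  \begin{gather*}
    \delta_{\tilde uz}e+\delta_{uz}(\delta_c e),\\
    T([c,a],b,uz)+T(a,[c,b],uz)+T(a,b,\tilde uz),
  \end{gather*}
  where $\tilde u=\delta_c u\in U_j$. So $D\circ\ad c$ differs from
  $\delta_c\circ D$ by an element of $N_j$, respectively $N'_j$. The
  induction hypothesis and Lemma \ref{raise} complete the proof.
\end{proof}

Let $k\geq 1$ and $i+j=k-1$. There is a linear map
\begin{equation*}
  \mu_{i,j}:\Sigma_i\otimes\Sigma_j\to B_k/B_{k-1},
\end{equation*}
which sends $\pi\otimes\pi'$ to the class of $\beta(u,u')$, where $u$
and $u'$ have symbols $\pi$ and $\pi'$. The images of these maps span
$B_k/B_{k-1}$.

\begin{proposition}\label{even}
  If $j$ is even, the map $\mu_{i,j}$ factors through the product
  $\Sigma_i\otimes\Sigma_j\to\Sigma_{k-1}$.
\end{proposition}

\begin{proof}
  We apply Lemma \ref{gluing}, whose third condition is empty since
  $j\neq 1$.

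  Let $u\in U_i$, $u'\in U_j$ and $e\in E$. By (\ref{H1}), one has
  \begin{equation*}
    e[y,u'z]-[y,eu'z]=-(\delta_y e)u'z=-(\delta_{u'z}e)y.
  \end{equation*}
  Therefore
  \begin{equation*}
    \beta(ue,u')-\beta(u,eu')=-u\circ\theta_D,\qquad
    D(z)=\delta_{u'z}e.
  \end{equation*}
  As $D\in N_j$, this lies in $B_{i+j}=B_{k-1}$ by Prop. \ref{errors}.
  This proves the first condition.

  Let now $i,j\geq 1$, $u\in U_{i-1}$ and $u'\in U_{j-1}$. Formula
  (\ref{F2}), with $u'z$ in place of $z$, gives
  \begin{multline*}
    \beta\big(u\,\ad a,(\ad b)u'\big)-\beta\big(u\,\ad b,(\ad a)u'\big)\\
    =\beta\big(u,(\ad[a,b])u'\big)-\beta\big(u\,\ad[a,b],u'\big)
    -u\circ\theta_D,
  \end{multline*}
  where $D(z)=T(a,b,u'z)$. The first two terms on the right are in
  $B_{k-1}$ by definition. As $D\in N'_{j-1}$, Prop. \ref{errors}
  shows that $\theta_D\in B_{j+1}$, so the last term is in $B_{k-1}$
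  as well. This proves the second condition.
\end{proof}

\begin{proposition}\label{odd}
  The images of the maps $\mu_{i,j}$ with $j$ even span $B_k/B_{k-1}$.
\end{proposition}

\begin{proof}
  Let $j$ be odd. It is enough to show that the image of $\mu_{i,j}$
  is contained in the sum of the images of the $\mu_{i+r,j-r}$ for
  $r\geq 1$. By (\ref{H3}), the quotient $U_j/U_{j-1}$ is spanned by
  the products $u'=\ad c_1\cdots\ad c_j$. Let $u''$ be the product of
  the same factors in the reverse order. Repeated use of the rule
  $[[c,p],q]=[c,[p,q]]-[p,[c,q]]$ gives
  \begin{equation*}
    [u'y,z]=(-1)^j[y,u''z]+\sum_l v_l[y,v'_lz],
  \end{equation*}
  where $v_l\in U_{r_l}$ and $v'_l\in U_{j-r_l}$ with $r_l\geq 1$.
  Subtracting the same formula with $y$ and $z$ exchanged, one gets
  \begin{equation*}
    \beta(1,u')+\beta(1,u'')=\sum_l\beta(v_l,v'_l).
  \end{equation*}
  Since $u''-u'\in U_{j-1}$, the left-hand side is $2\beta(1,u')$
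  modulo $B_j$. It remains to compose on the left with $u\in U_i$.
\end{proof}

Everything is now in place for the main result.

\begin{theorem}\label{main}
  The morphism $\phi:L\to\DP$ is injective. Equivalently, a Lie
  polynomial is an identity of the Witt algebra $W_1$, or of the Lie
  algebra $\lie_{\com}$, if and only if it is a consequence of the
  standard identity (\ref{standard}).
\end{theorem}

\begin{proof}
  The two statements are equivalent by Prop. \ref{generic}. By
  polarization, it is enough to show that $\phi$ is injective on each
  $L(I)$. We use induction on $n=|I|$, the case $n=1$ being clear.  Let $n\geq 2$ and let $f\in L(I)$ with $\phi(f)=0$. Choose two
  distinct variables $y,z\in I$ and let $I'=I\setminus\{y,z\}$. By
  Prop. \ref{symbols} with $m=n-1$, the map $\phi$ is injective on
  $\Sigma_l(I')$ for all $l\geq 0$.

  Let $g$ be the difference between $f$ and its image under the
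  transposition of $y$ and $z$. Then $\phi(g)=0$. The space $L(I)$ is
  spanned by the monomials $[x_1,[x_2,\dots,[x_{n-1},z]\dots]]$, in
  which one of the $x_i$ is $y$. These have the form $u[y,u'z]$.
  Therefore $g=\gamma(y,z)$ for some $k$ and some $\gamma\in B_k(I')$.

  Assume that $k\geq 1$. By Prop. \ref{even} and Prop. \ref{odd}, the
  class of $\gamma$ in $B_k/B_{k-1}$ is a sum, over the even integers
  $j$ with $0\leq j\leq k-1$, of the images of elements
  $\pi_j\in\Sigma_{k-1}(I')$ under the maps induced by
  $\mu_{k-1-j,j}$. Consider in $\phi(g)$ the terms in $y^{(r)}z^{(s)}$
  with $r+s=k$, and write $\eta^r\zeta^s$ in place of
  $y^{(r)}z^{(s)}$. The elements of $B_{k-1}(I')$ do not contribute to
  these terms. By (\ref{bracket}) and (\ref{leading}), their sum is
  \begin{equation*}
    (\zeta-\eta)\sum_{j\text{ even}}\phi(\pi_j)\,
    (\eta+\zeta)^{k-1-j}\,(\eta^j+\zeta^j).
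  \end{equation*}
  This sum must vanish. For $j$ even, $\eta^j+\zeta^j$ is not
  divisible by $\eta+\zeta$. So the polynomials
  $(\eta+\zeta)^{k-1-j}(\eta^j+\zeta^j)$ vanish to distinct orders
  along $\eta+\zeta=0$, and are linearly independent. Hence
  $\phi(\pi_j)=0$, and then $\pi_j=0$, for all $j$. This shows that
  $\gamma\in B_{k-1}$. Repeating the argument, one gets $\gamma=0$ and
  $g=0$.

  Thus $f$ is invariant under all transpositions of $I$, and is equal
  to its average over the permutations of $I$. But the average of a
  multilinear Lie monomial of degree at least $2$ is zero, because
  such a monomial contains a bracket of two variables. So $f=0$.
\end{proof}

The first non-trivial case, $n=5$, shows how the count works. Here
$I'$ has three elements, and the spaces
$\Sigma_0(I'),\dots,\Sigma_3(I')$ have dimensions $1,2,2,1$. For
$k=1,2,3,4$, the number of even integers $j$ between $0$ and $k-1$ is
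$1,1,2,2$. So the part of $L(I)$ which is skew-symmetric in $y$ and
$z$ has dimension $1+2+4+2=9$. In the free Lie algebra, this part has
dimension $12$. The three missing dimensions come from
(\ref{standard}).

\section{Applications to operads and rooted trees}

\subsection{Identities of the Lie algebras $\lie_\PP$}

\begin{corollary}
  Let $\PP$ be an augmented set-operad such that $\PP(n)$ is not empty
  for some $n\geq 2$. Then every identity of $\lie_\PP$ is a
  consequence of (\ref{standard}). If $\lie_\PP$ satisfies
  (\ref{standard}), this is a basis of its identities.
\end{corollary}

\begin{proof}
  The morphism of operads $\PP\to\com$ induces a morphism
  $\lie_\PP\to\lie_{\com}$. Iterating an operation of arity $n$ shows
  that the image contains $c_{1+m(n-1)}$ for all $m\geq 1$. An
  identity of $\lie_\PP$ holds in this image, so Prop. \ref{generic}
  and Theorem \ref{main} apply.
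\end{proof}

The associative and permutative operads have one orbit in each arity,
so their Lie algebra is $\lie_{\com}$ again. The operad $\NAP$ is at
the other extreme. The group $G_{\NAP}$ contains the characters of the
Connes-Kreimer Hopf algebra \cite{CL}. Hence $\lie_{\NAP}$ contains a
non-abelian free Lie algebra \cite{foissy,chapoton}, and has no
non-zero identity.

The theorem can also be read in the group. Call a Lie series $f$, in
finitely many variables, a \textbf{law} of $G_{\com}$ if it vanishes
on the logarithms of any elements of $G_{\com}$. Rescaling these
logarithms separates the homogeneous components of $f$. So $f$ is a
law if and only if all these components are consequences of
(\ref{standard}).

\subsection{Lie elements in rooted trees}

The pre-Lie operad has a basis indexed by labeled rooted trees
\cite{prelie}. The product of two trees $s$ and $t$ is the sum of all
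graftings of $s$ on a vertex of $t$, and its commutator generates a
copy of the operad $\Lie$. Let us send a tree with vertices $I$ to the
monomial $\prod_{x\in I}x^{(r_x)}$ of $\DP$, where $r_x$ is the number
of children of $x$. This turns the grafting product into
$(f,g)\mapsto fg'$. The image is the \textbf{Novikov operad}
\cite{DL}.

\begin{corollary}
  The suboperad of the Novikov operad generated by the commutator is
  the quotient of $\Lie$ by the single relation (\ref{standard}). In
  other words, a Lie element in the span of labeled rooted trees
  vanishes when only the numbers of children are remembered if and
  only if it is a consequence of (\ref{standard}).
\end{corollary}

\begin{proof}
  The composite map from $\Lie$ to $\DP$ is the one defined by
  (\ref{bracket}). Its kernel is given by Theorem \ref{main}.
\end{proof}

Molev \cite{molev} proved that, for $|I|=n$, the representation
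$\phi(L(I))$ of $\sym_n$ is isomorphic to the component of degree
$n-1$ of the quotient of $\QQ[x_1,\dots,x_n]$ by the symmetric
polynomials without constant term. Theorem \ref{main} transfers this
description to $L(I)$.

\begin{corollary}
  In arity $n$, the dimension of the quotient of $\Lie$ by
  (\ref{standard}) is the number of permutations of $n$ letters with
  $n-1$ inversions. The first values are $1,1,2,6,20,71,259$.
\end{corollary}

\subsection{Products of vector fields}

Vector fields can also be composed, as differential operators acting
on functions. Let $\psi$ be the morphism from the free associative
algebra $\QQ\langle X\rangle$ to the algebra $\DP[\partial]$ of
differential operators which sends $x$ to $x^{(0)}\partial$. To find
its kernel, we first remove the scalars from the definition of
$\Sigma$.

\begin{lemma}\label{noscalars}
  For $k\geq 1$, the space $\Sigma_k$ is the component of degree $k$
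  in the quotient of $\Sym_\QQ(L)$ by the ideal generated by the
  elements $J(a,b,c)$.
\end{lemma}

\begin{proof}
  The space $Q$ of Lemma \ref{inQ} is an $L$-module. Fix $a,b,c$, let
  $T=T(a,b,c)$ and let $m(v,w)=\cyc[a,v]\cdot[[b,c],w]$. Let $v$ act
  on the relation $\cyc[b,c]\cdot[a,w]=0$ of (\ref{vanish}). Using the
  same relation for $[v,w]$, one gets
  \begin{equation*}
    \cyc[b,c]\cdot[[v,a],w]=m(w,v).
  \end{equation*}
  By (\ref{exchange}) and (\ref{defT}), the left-hand side is
  $-m(v,w)+(Tv)\cdot w$. Hence
  \begin{equation*}
    (Tv)\cdot w=m(v,w)+m(w,v)=v\cdot(Tw).
  \end{equation*}
  It follows that the element $\cyc a[b,c]$ of the enveloping algebra
  of $L$ acts on $Q$ by $v\cdot w\mapsto 3\,(Tv)\cdot w$. So the map
  $v\cdot w\mapsto(Tv)\cdot w$ is well defined on $Q$.

  By iteration, for every scalar $e$, the map $v\cdot
  w\mapsto(ev)\cdot w$ is well defined on $Q$. Therefore the relations
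  $(ev)\cdot w=v\cdot(ew)$ and $\cyc(ea)\cdot[b,c]=0$ already hold in
  $Q$. These and their multiples are the relations which define
  $\Sigma_k$.
\end{proof}

\begin{theorem}
  The kernel of $\psi$ is the two-sided ideal generated by the
  elements
  \begin{equation}\label{weak}
    \sum_{\sigma\in\sym_3}\sgn(\sigma)\,
    a_{\sigma(1)}a_{\sigma(2)}a_{\sigma(3)},
  \end{equation}
  where $a_1,a_2,a_3$ are Lie polynomials.
\end{theorem}

\begin{proof}
  In each coefficient of a product of three vector fields, the fields
  carry at most two derivatives in total. As in Prop. \ref{wronskian},
  skew-symmetry forces the elements (\ref{weak}) to be in the kernel.
  Let $R$ be the quotient of $\QQ\langle X\rangle$ by these elements.

  Let us check that Lie polynomials satisfy (\ref{standard}) in $R$.
  For $0\leq i\leq 4$, let $w_i$ be the alternating sum, over the
  permutations of $a_1,\dots,a_4$, of $a_1\cdots a_i\,y\,a_{i+1}\cdots
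  a_4$. The left-hand side of (\ref{standard}) is a linear combination
  of the $w_i$. For $i\neq 2$, there are three adjacent alternated
  letters, so $w_i=0$. Multiplying the relation (\ref{weak}) for
  $a_1,a_2,y$ on the right by $a_3a_4$ and alternating gives
  $w_2-w_1+w_0=0$. So $w_2=0$ too.

  Thus $L$ maps to $R$. Let $R_k$ be the span of the products of at
  most $k$ elements of its image. For $k\geq 1$, there is a surjection
  $\Sym^k_\QQ(L)\to R_k/R_{k-1}$. It vanishes on the multiples of
  $J(a,b,c)$ by (\ref{weak}), so it factors through $\Sigma_k$ by
  Lemma \ref{noscalars}.

  Let $f\in R_k(I)$ with $\psi(f)=0$ and $k\geq 1$. Its class comes
  from some $\pi\in\Sigma_k(I)$, and the coefficient of $\partial^k$
  in $\psi(f)$ is $\phi(\pi)$. Theorem \ref{main} and Prop.
  \ref{symbols} imply that $\pi=0$, so $f\in R_{k-1}$. As $\psi$ is
  injective on $R_0=\QQ$, one finally gets $f=0$. The general case
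  follows from the multilinear one by polarization.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBGW} C. Bai, R. Bai, L. Guo and Y. Wu. Transposed Poisson
  algebras, Novikov-Poisson algebras and 3-Lie algebras. \emph{J.
    Algebra}, 632:535--566, 2023.

\bibitem{chapoton} F. Chapoton. Free pre-Lie algebras are free as Lie
  algebras. \emph{Canad. Math. Bull.}, 53:425--437, 2010.

\bibitem{prelie} F. Chapoton and M. Livernet. Pre-Lie algebras and the
  rooted trees operad. \emph{Internat. Math. Res. Notices},
  (8):395--408, 2001.

\bibitem{CL} F. Chapoton and M. Livernet. Relating two Hopf algebras
  built from an operad. arXiv:0707.3725, 2007.

\bibitem{CK} A. Connes and D. Kreimer. Hopf algebras, renormalization
  and noncommutative geometry. \emph{Comm. Math. Phys.}, 199:203--242,
  1998.

\bibitem{DL} A. Dzhumadil'daev and C. L\"ofwall. Trees, free
  right-symmetric algebras, free Novikov algebras and identities.
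  \emph{Homology Homotopy Appl.}, 4:165--190, 2002.

\bibitem{filippov} V. T. Filippov. On $\delta$-derivations of Lie
  algebras. \emph{Siberian Math. J.}, 39:1218--1230, 1998.

\bibitem{foissy} L. Foissy. Finite-dimensional comodules over the Hopf
  algebra of rooted trees. \emph{J. Algebra}, 255:89--120, 2002.

\bibitem{FKK} J. A. Freitas, P. Koshlukov and A. Krasilnikov.
  $\mathbb{Z}$-graded identities of the Lie algebra $W_1$. \emph{J.
    Algebra}, 427:226--251, 2015.

\bibitem{KM} M. Kapranov and Yu. Manin. Modules and Morita theorem for
  operads. \emph{Amer. J. Math.}, 123:811--838, 2001.

\bibitem{KKM} A. A. Kirillov, M. L. Kontsevich and A. I. Molev.
  Algebras of intermediate growth. \emph{Selecta Math. Soviet.},
  9:137--153, 1990.

\bibitem{KOU} A. A. Kirillov, V. Yu. Ovsienko and O. D. Udalova.
  Identities in the Lie algebra of vector fields on the real line.
  \emph{Selecta Math. Soviet.}, 10:7--17, 1991.

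\bibitem{molev} A. I. Molev. On the algebraic structure of the Lie
  algebra of vector fields on the line. \emph{Math. USSR-Sb.},
  62:83--94, 1989.

\bibitem{raz85} Yu. P. Razmyslov. Simple Lie algebras satisfying the
  standard Lie identity of degree 5. \emph{Izv. Akad. Nauk SSSR Ser.
    Mat.}, 49:592--634, 1985.

\bibitem{razbook} Yu. P. Razmyslov. \emph{Identities of algebras and
    their representations}. Translations of Mathematical Monographs
  138, American Mathematical Society, 1994.

\end{thebibliography}

\end{document}
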